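\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Kwapie\'n and Grothendieck theorems]
{Kwapie\'n and Grothendieck theorems for operator spaces of cotype 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Kwapie\'n and Pisier, type 2 and cotype 2 force an operator between Banach spaces to factor through a Hilbert space. The notions of cotype used so far for operator spaces do not explain the operator space Grothendieck theorem in this way. We introduce notions for which noncommutative $L_p$ has type $\min(p,2)$ and cotype $\max(p,2)$, and we prove both theorems, with subquotients of $R\oplus C$ in place of Hilbert spaces. In particular, these subquotients are exactly the operator spaces of type 2 and cotype 2. We also prove a Maurey factorization for cb-maps from a $C^*$-algebra into a space of cotype $q$, including $q=2$.
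\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's program for operator spaces asks which factorization theorems of Banach space theory hold for completely bounded maps. Its central result is due to Pisier and Shlyakhtenko \cite{PS} and to Haagerup and Musat \cite{HM}: every cb-map from a $C^*$-algebra into the dual of a $C^*$-algebra factors through the direct sum of a row and a column Hilbert space. Xu \cite{X} proved a version for noncommutative $L_p$ spaces.

For Banach spaces, results of this kind are special cases of three theorems about type and cotype.
\begin{itemize}
\item Every operator from a space of type 2 into a space of cotype 2 factors through a Hilbert space (Kwapie\'n \cite{Kw}).
\item The same holds for approximable operators $X\to Y$ when $X^*$ and $Y$ have cotype 2. This is Pisier's abstract Grothendieck theorem \cite{P80}.
\item An operator $u$ from $C(K)$ into a space of cotype $q$ satisfies $\norm{ux}\le C\norm{x}^{1-2/q}(\int|x|^2d\mu)^{1/q}$ for some probability measure $\mu$ (Maurey \cite{Mau}, Pisier \cite{P86}).
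\end{itemize}

Junge and Lee \cite{JL} proved a Maurey theorem for maps into $OH$, and pointed out that the right concept of cotype for operator spaces was not understood. Junge and Parcet \cite{JP10} then obtained a factorization through $L_r$, $r>q$, for maps into any space of cb-cotype $q$. However, $R$, $C$ and the trace class have no finite cb-cotype, so this theory does not reach the Grothendieck theorem. For the quantized Rademacher systems, $L_p$ has sharp cotype $\max(p,p')$ \cite{JP05}, and the corresponding Kwapie\'n theorem characterizes the single space $OH$ \cite{GP}. Lee's Kwapie\'n theorem \cite{Lee} concerns a homogeneous Hilbertian space which is fixed in advance.

In this paper we give notions of type and cotype for which all three theorems hold. Let $\varphi$ be a faithful state on $M_N$ with density $\rho$. For $x\in M_N\otimes E$ put
\[
\norm{x}_{L_p(\varphi;E)}=\|\rho^{\frac1{2p}}x\rho^{\frac1{2p}}\|_{S_p^N(E)},
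\]
where $S_p^N(E)$ is Pisier's vector-valued Schatten class. Let $1\le p\le2\le q<\infty$, and let $(\eps_k)$ be independent random signs. We say that $u:E\to F$ has \emph{matrix type $p$} if
\begin{equation}\label{type}
\Big(\E\Big\|\sum_k\eps_k u(x_k)\Big\|_{L_p(\varphi;F)}^p\Big)^{\frac1p}
\le t_p(u)\Big(\sum_k\norm{x_k}_{M_N(E)}^p\Big)^{\frac1p},
\end{equation}
and that $F$ has \emph{matrix cotype $q$} if
\begin{equation}\label{cotype}
\Big(\sum_k\norm{z_k}_{L_1(\varphi;F)}^q\Big)^{\frac1q}
\le c_q(F)\Big(\E\Big\|\sum_k\eps_kz_k\Big\|_{L_q(\varphi;F)}^q\Big)^{\frac1q}.
\end{equation}
Both inequalities are required for all $N$, all $\varphi$ and all finite families, and $t_p(u)$, $c_q(F)$ denote the best constants. We write $t_p(E)=t_p(I_E)$. The cb-cotype of \cite{JP10} has $L_q$ on the left of \eqref{cotype}. Using $L_1$ there restores the classical exponents: for $1\le r<\infty$, noncommutative $L_r$ has matrix type $\min(r,2)$ and matrix cotype $\max(r,2)$.

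A \emph{subquotient of $R\oplus C$} is an operator space $S/S_0$, where $S_0\subseteq S\subseteq H_r\oplus K_c$ are closed subspaces and $H,K$ are arbitrary Hilbert spaces. Let $\gamma(u)$ be the infimum of $\norm{u_1}_{cb}\norm{u_2}_{cb}$ over the factorizations $u=u_2u_1$ through such a space. Our first result is an operator space Kwapie\'n theorem.

\begin{thm}\label{thm-K}
If $E$ has matrix type 2 and $F$ has matrix cotype 2, then every cb-map $u:E\to F$ satisfies
\[
\gamma(u)\le 6\,t_2(E)\,c_2(F)\norm{u}_{cb}.
\]
An operator space is completely isomorphic to a subquotient of $R\oplus C$ if and only if it has matrix type 2 and matrix cotype 2.
\end{thm}

Call $u$ \emph{approximable} if it is the pointwise limit of a net of finite rank maps with bounded cb-norms. Every cb-map is approximable when $E$ or $F$ has the completely bounded approximation property. The abstract Grothendieck theorem takes the following form.

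\begin{thm}\label{thm-G}
If $E^*$ and $F$ have matrix cotype 2, then every approximable map $u:E\to F$ factors through a subquotient of $R\oplus C$, and
\[
\gamma(u)\le c\,\big(c_2(E^*)c_2(F)\big)^{\frac32}\norm{u}_{cb},
\]
where $c$ is an absolute constant.
\end{thm}

For $C^*$-algebras and for exact spaces, \cite{PS,HM} give a factorization through $H_r\oplus K_c$ itself. In our generality subquotients cannot be avoided. Indeed, $OH$ is completely isomorphic to one of them \cite{P04}, so both theorems apply to its identity, and $OH$ is not exact. The proofs in \cite{PS,HM,X} use the multiplication of an ambient algebra, whereas our hypotheses involve only matrix norms.

When the domain is a $C^*$-algebra, no approximation is needed and every cotype is allowed. For a functional $f$ on $A$, let $f_N:M_N(A)\to M_N$ be its amplification.

\begin{thm}\label{thm-M}
Let $A$ be a $C^*$-algebra, let $F$ have matrix cotype $q$ with $2\le q<\infty$, and let $u:A\to F$ be a cb-map. There is a state $f$ on $A$ such that, for all $N$ and all $x\in M_N(A)$,
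\[
\norm{u(x)}_{M_N(F)}\le K\norm{u}_{cb}\norm{x}^{1-\frac2q}\norm{f_N(x^*x+xx^*)}^{\frac1q}.
\]
Here $K$ depends only on $q$ and $c_q(F)$. For $q=2$, the map $u$ factors through a subspace of some $H_r\oplus K_c$.
\end{thm}

Thus the little Grothendieck theorem holds for every space of matrix cotype 2, although its completely 2-summing form fails even for $OH$ \cite{J05}.

\medskip
\noindent{\bf Problem.} Can approximability be dropped in Theorem \ref{thm-G}? We do not know. For Banach spaces it cannot.
\medskip

Our approach starts from duality. To bound $\gamma(u)$ it suffices to bound $T\otimes u$, where $T$ is a map between matrix algebras that contracts the row and column $L_2$ norms of two given states. Such a map is in general far from completely bounded. But its fermionic second quantization is completely positive and preserves the states, so it acts on every vector-valued $L_2$ space. Type 2 takes us from a matrix to its second quantization, and cotype 2 takes us back. As in Kwapie\'n's proof, both steps rest on a central limit theorem. The main technical point is that this limit preserves the vector-valued norms for an \emph{arbitrary} operator space.

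Matrix cotype 2 passes to quotients by suitable subspaces. This gives an operator space version of the theorem of Kislyakov \cite{Ki} and Pisier \cite{P78} on spaces with small annihilators.

\begin{cor}\label{cor-small}
Let $\M,\N$ be von Neumann algebras, and let $X\subseteq\M_*$, $Y\subseteq\N_*$ be closed subspaces. Suppose each is completely isomorphic to a subquotient of $R\oplus C$ or of a noncommutative $L_r$ space with $1<r<\infty$. Then $\N_*/Y$ has matrix cotype 2, and every approximable map from $X^\perp\subseteq\M$ into $\N_*/Y$ factors through a subquotient of $R\oplus C$.
\end{cor}

Section \ref{sec-prelim} contains the basic facts and examples. The dual criterion is proved in Section \ref{sec-dual}, and the central limit theorem in Section \ref{sec-clifford}. They are combined in Section \ref{sec-type} to give Theorem \ref{thm-K}. In Section \ref{sec-Kconvex} we deduce Theorem \ref{thm-G} and Corollary \ref{cor-small}. The last section proves Theorem \ref{thm-M}.

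\section{Preliminaries and Notations}\label{sec-prelim}

We refer to \cite{ER,P03} for operator spaces. All states on matrix algebras that are used to define $L_p$ norms are faithful, and $\tau$ denotes a normalized trace. We write $u(x)$ for $(I_{M_N}\otimes u)(x)$. Recall that
\[
\norm{z}_{S_p^N(E)}=\inf_{z=ayb}\norm{a}_{2p}\norm{y}_{M_N(E)}\norm{b}_{2p}.
\]
The following facts come from \cite[Chapter 1]{P98}.

The norms of $L_p(\varphi;E)$ increase with $p$, and
\[
L_p(\varphi;E)=[M_N(E),L_1(\varphi;E)]_{\frac1p}.
\]
These spaces respect subspaces and quotients of $E$, and a cb-map $u$ acts on them with norm at most $\norm{u}_{cb}$. In a basis where $\rho$ is diagonal with entries $\rho_i$, we have $L_p(\varphi;E)^*=L_{p'}(\varphi;E^*)$ for the bracket
\begin{equation}\label{bracket}
[x,y]_\varphi=\sum_{i,j}\sqrt{\rho_i\rho_j}\,\langle x_{ij},y_{ij}\rangle .
\end{equation}
Finally, $\norm{x}_{M_N(E)}$ is the supremum of $\norm{axb}_{S_1^N(E)}$ over invertible $a,b$ with $\norm{a}_2=\norm{b}_2=1$. Taking $\rho=\frac12(a^*a+bb^*)$ gives
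\begin{equation}\label{sup}
\norm{x}_{M_N(E)}\le2\sup_\varphi\norm{x}_{L_1(\varphi;E)}.
\end{equation}

Let $\psi$ be a state on $M_{N'}$ with density $\sigma$. We call a completely positive map $\Phi:(M_N,\varphi)\to(M_{N'},\psi)$ \emph{$K$-Markov} if $\Phi(1)\le K1$ and $\psi\circ\Phi\le K\varphi$. Define $\Phi^\dagger:M_{N'}\to M_N$ by
\[
\tr\big(\rho^{\frac12}\Phi^\dagger(b)\rho^{\frac12}a\big)=\tr\big(\sigma^{\frac12}b\,\sigma^{\frac12}\Phi(a)\big).
\]

\begin{lem}\label{lem-markov}
If $\Phi$ is $K$-Markov, then so is $\Phi^\dagger$. Moreover, for every operator space $E$ and $1\le p\le\infty$,
\[
\norm{\Phi\otimes I_E:L_p(\varphi;E)\to L_p(\psi;E)}\le K.
\]
\end{lem}

\begin{proof}
We have $\Phi^\dagger(b)=\rho^{-1/2}\Phi_*(\sigma^{1/2}b\sigma^{1/2})\rho^{-1/2}$, where $\Phi_*$ is the trace adjoint. So $\Phi^\dagger$ is completely positive, and $\dagger$ exchanges the two inequalities in the definition.

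The norm estimate is clear for $p=\infty$. The map $\rho^{1/2}a\rho^{1/2}\mapsto\sigma^{1/2}\Phi(a)\sigma^{1/2}$ is completely positive and multiplies the trace of a positive matrix by at most $K$. It therefore has cb-norm at most $K$ on the trace class. This is the case $p=1$, and the other cases follow by interpolation.
\end{proof}

In particular, slice maps by states are contractive. State preserving automorphisms and the map $x\mapsto1\otimes x$ are isometric. So is multiplication by a unitary that commutes with $\rho$.

\begin{prop}\label{prop-ex}
\begin{itemize}
\item[(1)] If the Banach space $S_r(E)$ has type $p$ for some $r\ge p$, then $E$ has matrix type $p$. If $S_r(F)$ has cotype $q$ for some $r\le q$, then $F$ has matrix cotype $q$.
\item[(2)] For $1\le r<\infty$, every noncommutative $L_r$ space has matrix type $\min(r,2)$ and matrix cotype $\max(r,2)$.
\item[(3)] We have $c_2(F)\le t_2(F^*)$ and $c_q(F^{**})=c_q(F)$.
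\item[(4)] Subquotients of $R\oplus C$ have matrix type 2 and matrix cotype 2, with absolute constants.
\end{itemize}
\end{prop}

\begin{proof}
(1) The two norms in \eqref{type}, and the two norms in \eqref{cotype}, are separated by the norm of $L_r(\varphi;\cdot)$.

(2) The space $S_r(L_r(\M))$ is a noncommutative $L_r$ space. It has Banach type $\min(r,2)$ and cotype $\max(r,2)$ \cite{PX}, so (1) applies.

(3) Given $z_k$, choose $y_k\in M_N(F^*)$ with $\sum\norm{y_k}^2=1$ such that $\sum[z_k,y_k]_\varphi$ is the left side of \eqref{cotype}. This sum equals $\E[\sum\eps_kz_k,\sum\eps_ky_k]_\varphi$, and \eqref{type} gives the first claim. The second follows by taking biduals in \eqref{cotype}.

(4) An element $X$ of $M_N(K_c)$ is an operator $\ell_2^N\to\ell_2^N\otimes K$. Its polar decomposition shows that $\|\rho^{1/4}X\|_{S_2^N(K_c)}\le\norm{X}_4$. Hence
\[
\norm{x}_{L_2(\varphi;K_c)}\le\|x\rho^{\frac14}\|_4\le\norm{x}_{M_N(K_c)} .
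\]
Since $S_4$ has type 2, the space $K_c$ has matrix type 2. The same holds for $H_r$, and thus for $H_r\oplus K_c$. Matrix type passes to subspaces, and it passes to quotients by lifting the $x_k$. The dual of a subquotient of $R\oplus C$ is completely 2-isomorphic to another one, so (3) gives the cotype.
\end{proof}

For $N=1$, \eqref{type} and \eqref{cotype} are the Banach space conditions. The exponents in (2) are therefore sharp in infinite dimensions.

\section{The dual problem}\label{sec-dual}

We call a linear map $T:(M_N,\varphi)\to(M_{N'},\psi)$ \emph{admissible} if
\[
T(a^*)=T(a)^*\quad\text{and}\quad\psi\big(T(a)^*T(a)\big)\le\varphi(a^*a)\qquad(a\in M_N).
\]
The next criterion uses the symmetrized Haagerup norm of Oikhberg and Pisier \cite{OP}.

\begin{prop}\label{prop-dual}
Let $u:E\to F$ be a linear map such that
\begin{equation}\label{crit}
\norm{(T\otimes u)(x)}_{L_1(\psi;F)}\le K\norm{x}_{M_N(E)}
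\end{equation}
for every admissible $T:(M_N,\varphi)\to(M_{N'},\psi)$ and every $x\in M_N(E)$. Then $\gamma(u)\le6K$.
\end{prop}

\begin{proof}
There are $\ell_1$-sums $Z,Z'$ of finite dimensional trace classes, a complete quotient map $Q:Z\to E$, and a complete isometry $j:F\to(Z')^*$. Consider the bilinear form $\theta(z,z')=\langle juQz,z'\rangle$. We claim that
\begin{equation}\label{claim}
|\langle\theta,w\rangle|\le6K\max\big(\norm{w}_{Z\otimes_hZ'},\norm{{}^tw}_{Z'\otimes_hZ}\big)
\qquad(w\in Z\otimes Z').
\end{equation}

Assume that the maximum is at most 1. By density we may suppose that $w\in\B^*\otimes(\B')^*$, where $\B^*\subseteq Z$ and $(\B')^*\subseteq Z'$ are finite subsums. Here $\B\subseteq M_N$ and $\B'\subseteq M_{N'}$ are algebras of block diagonal matrices. The restrictions of $Q$ and $j^*$ to these subsums correspond to contractions
\[
x=\sum_l a_l\otimes e_l\in\B\otimes_{\min}E,\qquad
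y=\sum_m b_m\otimes e_m^*\in\B'\otimes_{\min}F^*,
\]
and $\langle\theta,w\rangle=\sum_{l,m}w(a_l,b_m)\langle ue_l,e_m^*\rangle$.

Extend $w$ to a bilinear form on $M_N\times M_{N'}$ by the conditional expectations onto $\B$ and $\B'$. The Haagerup tensor product is injective and self-dual. Hence there are states $f_1,f_2,g_1,g_2$, not necessarily faithful, with
\[
|w(a,b)|^2\le f_1(aa^*)g_1(b^*b),\qquad |w(a,b)|^2\le f_2(a^*a)g_2(bb^*).
\]
Put $\varphi=\frac13(f_1+f_2+\tau)$ and $\psi=\frac13(g_1+g_2+\tau)$, and define $T$ by $w(a,b)=3[Ta,b]_\psi$. For the bracket \eqref{bracket}, the norms $\psi(b^*b)^{1/2}$ and $\psi(bb^*)^{1/2}$ are dual to each other. Therefore
\[
\psi\big(T(a)T(a)^*\big)\le\varphi(aa^*),\qquad\psi\big(T(a)^*T(a)\big)\le\varphi(a^*a).
\]
The map $a\mapsto T(a^*)^*$ satisfies the same two inequalities. Thus $T=T_1+iT_2$ with $T_1,T_2$ admissible, and \eqref{crit} yields
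\[
|\langle\theta,w\rangle|=3\,\big|[(T\otimes u)(x),y]_\psi\big|\le6K .
\]
This proves \eqref{claim}.

By the Hahn--Banach theorem, $\theta=\theta_1+\theta_2$, where $\theta_1\in(Z\otimes_hZ')^*$ and ${}^t\theta_2\in(Z'\otimes_hZ)^*$ have norms with sum at most $6K$. The associated maps $Z\to(Z')^*$ factor through a row and a column Hilbert space respectively, with the same norms \cite{ER}. So $juQ=\beta\alpha$, with
\[
\alpha:Z\to H_r\oplus K_c,\qquad\norm{\alpha}_{cb}\le1,\qquad\norm{\beta}_{cb}\le6K.
\]
Let $S$ and $S_0$ be the closures of $\alpha(Z)$ and $\alpha(\ker Q)$. Then $\alpha$ induces a complete contraction $E\to S/S_0$. The map $\beta$ sends $S$ into $j(F)$ and vanishes on $S_0$, so it induces a map $S/S_0\to F$. The composition of the two induced maps is $u$.
\end{proof}

\section{Embeddings into Clifford algebras}\label{sec-clifford}

In this section $N$, $N'$ and $n$ are even.

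\subsection{Second quantization}
Let $\Hi$ be $M_N$ with the inner product $\langle a,b\rangle=\varphi(a^*b)$. Let $\ell(h)$ denote the creation operators on the antisymmetric Fock space $\Lambda(\Hi)$, and put
\[
G(a)=\ell(a)+\ell(a^*)^*\qquad(a\in M_N).
\]
The map $G$ is linear, and
\begin{equation}\label{car}
G(a)^*=G(a^*),\qquad G(a)G(b)+G(b)G(a)=\varphi(ab+ba)1 .
\end{equation}
The algebra $\Cl$ generated by the $G(a)$ is the Clifford algebra on $N^2$ generators. Since $N$ is even, it is a full matrix algebra. The vacuum state $\omega$ is given by Wick's formula
\begin{equation}\label{wick}
\omega\big(G(a_1)\cdots G(a_k)\big)=\sum_{\nu}(-1)^{\mathrm{cr}(\nu)}\prod_{\{l<r\}\in\nu}\varphi(a_la_r),
\end{equation}
where $\nu$ runs over the pair partitions of $\{1,\dots,k\}$ and $\mathrm{cr}(\nu)$ counts crossings. We denote by $\Hi',G',\Cl',\omega'$ the same objects for $(M_{N'},\psi)$. The following lemma is standard, and we include the short proof.

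\begin{lem}\label{lem-gamma}
If $T:(M_N,\varphi)\to(M_{N'},\psi)$ is admissible, there is a unital completely positive map $\Gamma:\Cl\to\Cl'$ with $\omega'\circ\Gamma=\omega$ and $\Gamma(G(a))=G'(Ta)$.
\end{lem}

\begin{proof}
As a map $\Hi\to\Hi'$, $T$ is a contraction. It therefore dilates to an isometry $V=T\oplus V_0:\Hi\to\Hi'\oplus\Hi$. The operators
\[
\ell(Va)+\ell(V(a^*))^*=G'(Ta)+G''(a),\qquad G''(a)=\ell(V_0a)+\ell(V_0(a^*))^*,
\]
on $\Lambda(\Hi'\oplus\Hi)$ satisfy \eqref{car} and \eqref{wick}. So they define a representation of $\Cl$ that preserves the vacuum state. Let $\Gamma$ be its compression to $\Lambda(\Hi')$. The operators $G'(b)$ reduce $\Lambda(\Hi')$ and anticommute with the $G''(a)$. The compression of a product of operators $G''(a)$ is a scalar, and is zero when the number of factors is odd. Hence $\Gamma$ takes values in $\Cl'$ and has the stated properties.
\end{proof}

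\subsection{The central limit theorem}
Let $s_1,\dots,s_n$ be anticommuting self-adjoint unitaries generating $M_{2^{n/2}}$. Put
\[
\A_n=M_{2^{n/2}}\otimes M_N^{\otimes n},\qquad\varphi_n=\tau\otimes\varphi^{\otimes n},\qquad
G_n(a)=\frac1{\sqrt n}\sum_{i=1}^ns_i\otimes\pi_i(a),
\]
where $\pi_i$ is the embedding of $M_N$ as the $i$-th tensor factor. For self-adjoint $a$ we have $G_n(a)^2=\frac1n\sum_i1\otimes\pi_i(a^2)$. So $\norm{G_n(a)}$ is bounded in $n$ for every $a$.

For a noncommutative polynomial $P$, let $P(G_n)$ and $P(G)$ denote its values at $(G_n(e_{ij}))_{i,j}$ and $(G(e_{ij}))_{i,j}$. Then
\begin{equation}\label{moments}
\lim_n\varphi_n\big(P(G_n)\big)=\omega\big(P(G)\big).
\end{equation}
Indeed, $\tau(s_{i_1}\cdots s_{i_k})$ vanishes unless every index occurs an even number of times. The terms in which some index occurs at least four times contribute $O(1/n)$, and the others give \eqref{wick}. This is the fermionic central limit theorem \cite{Sp}, which Junge \cite{J06} used for embeddings into noncommutative $L_1$.

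Let $\rho_n$ and $D$ be the densities of $\varphi_n$ and $\omega$. Clearly $\rho_n^tG_n(a)\rho_n^{-t}=G_n(\rho^ta\rho^{-t})$ for real $t$. Hence
\[
\varphi_n\big(G_n(a)P(G_n)\big)=\varphi_n\big(P(G_n)G_n(\rho a\rho^{-1})\big),
\]
and in the limit $DG(a)=G(\rho a\rho^{-1})D$. The kernel of $D$ is thus invariant under the full matrix algebra $\Cl$, so $\omega$ is faithful. The matrix units in an eigenbasis of $\rho$ are eigenvectors of $a\mapsto\rho a\rho^{-1}$. Applying the last identity to them, we get
\begin{equation}\label{modular}
D^tG(a)D^{-t}=G(\rho^ta\rho^{-t})\qquad(t\in\mathbb R).
\end{equation}

Convergence of moments does not by itself control vector-valued norms. To obtain such control we construct Markov maps in both directions.

\begin{prop}\label{prop-clt}
For every operator space $F$ and every $z\in M_N\otimes F$,
\[
\lim_n\norm{(G_n\otimes I_F)(z)}_{L_2(\varphi_n;F)}=\norm{(G\otimes I_F)(z)}_{L_2(\omega;F)} .
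\]
\end{prop}

\begin{proof}
Fix $K>1$. Let $(f_{kl})$ be matrix units of $\Cl$, and choose polynomials $Q_k$ with $Q_k(G)=f_{k1}$. Put $v_k=Q_k(G_n)$ and $m_n=\sum_kv_kv_k^*$. There is $L\ge1$ such that $0\le m_n\le L$ for all $n$. By approximating $\min(1,t^{-1/2})$, choose a real polynomial $h$ with $h(1)=1$ and $th(t)^2\le K$ on $[0,L]$. Define
\[
J_n:\Cl\to\A_n,\qquad J_n(f_{kl})=h(m_n)v_kv_l^*h(m_n).
\]
This map is completely positive, and $J_n(1)=m_nh(m_n)^2\le K$.

Since $\sum_kf_{k1}f_{k1}^*=1$, for every $c\in\Cl$ there is a polynomial $P_c$, independent of $n$, such that
\[
J_n(c)=P_c(G_n)\quad\text{and}\quad P_c(G)=c .
\]
By \eqref{moments}, $\varphi_n\circ J_n\to\omega$. As $\omega$ is a faithful state on a finite dimensional algebra, $J_n$ is $K$-Markov for large $n$.

Let $a\in M_N$. The element $r_n=J_n(G(a))-G_n(a)$ is the value at $G_n$ of a fixed polynomial that vanishes at $G$. So \eqref{moments} gives
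\begin{equation}\label{up}
\norm{r_n}_{L_2(\varphi_n)}^4\le\varphi_n(r_n^*r_n)\varphi_n(r_nr_n^*)\longrightarrow0 .
\end{equation}
Put $\tilde a=\rho^{-1/2}a\rho^{1/2}$. For every $c\in\Cl$, \eqref{moments} and \eqref{modular} give
\[
\tr\big(\rho_n^{\frac12}G_n(a)\rho_n^{\frac12}J_n(c)\big)=\varphi_n\big(G_n(\tilde a)J_n(c)\big)
\longrightarrow\omega\big(G(\tilde a)c\big)=\tr\big(D^{\frac12}G(a)D^{\frac12}c\big).
\]
In other words,
\begin{equation}\label{down}
J_n^\dagger\big(G_n(a)\big)\longrightarrow G(a)\quad\text{in }\Cl .
\end{equation}

The element $z$ is a fixed finite sum of elementary tensors, so \eqref{up} and \eqref{down} also hold for $z$ in the vector-valued $L_2$ norms. Apply Lemma \ref{lem-markov} to $J_n$ and to $J_n^\dagger$. Omitting $I_F$ from the notation, we obtain
\[
\limsup_n\norm{G_n(z)}\le K\norm{G(z)},\qquad\norm{G(z)}\le K\liminf_n\norm{G_n(z)} .
\]
Now let $K\to1$.
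\end{proof}

\section{A result for maps of type 2}\label{sec-type}

\begin{thm}\label{thm-core}
If $u:E\to F$ has matrix type 2 and $F$ has matrix cotype 2, then
\[
\gamma(u)\le6\,t_2(u)\,c_2(F).
\]
\end{thm}

\begin{proof}
We verify \eqref{crit}. Let $T$ be admissible and $x\in M_N(E)$. Replacing $T$ and $x$ by $I_{M_2}\otimes T$ and $1\otimes x$, with the trace on $M_2$, we may assume that $N$ and $N'$ are even.

For $z\in M_N\otimes F$, the elements $z_i=s_i\otimes\pi_i(z)$ have the same norm as $z$ in each $L_p(\cdot\,;F)$. For any choice of signs, $s_i\mapsto\eps_is_i$ defines a state preserving automorphism of $\A_n$. Hence
\[
\Big\|\sum_{i=1}^n\eps_iz_i\Big\|_{L_2(\varphi_n;F)}=\sqrt n\,\norm{G_n(z)}_{L_2(\varphi_n;F)} .
\]
We apply \eqref{type} to the elements $s_i\otimes\pi_i(x)$ and let $n\to\infty$. By Proposition \ref{prop-clt},
\[
\norm{G(u(x))}_{L_2(\omega;F)}\le t_2(u)\norm{x}_{M_N(E)} .
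\]
In the same way, \eqref{cotype} gives, for every $z'\in M_{N'}\otimes F$,
\[
\norm{z'}_{L_1(\psi;F)}\le c_2(F)\norm{G'(z')}_{L_2(\omega';F)} .
\]
Take $z'=(T\otimes u)(x)$. With $\Gamma$ as in Lemma \ref{lem-gamma}, we have $G'(z')=(\Gamma\otimes I_F)G(u(x))$. Since $\Gamma$ is 1-Markov, Lemma \ref{lem-markov} yields
\[
\norm{G'(z')}_{L_2(\omega';F)}\le\norm{G(u(x))}_{L_2(\omega;F)} .
\]
These three inequalities give \eqref{crit} with $K=t_2(u)c_2(F)$, and Proposition \ref{prop-dual} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-K}]
The estimate follows from $t_2(u)\le t_2(E)\norm{u}_{cb}$. If the identity of $E$ factors through a subquotient of $R\oplus C$, then $E$ is completely isomorphic to a subspace of it, which is again a subquotient. The converse is Proposition \ref{prop-ex}(4).
\end{proof}

\begin{rem}
By Proposition \ref{prop-ex}(1), $E$ is completely isomorphic to a subquotient of $R\oplus C$ whenever the Banach space $S_p(E)$ has type 2 for some $p\ge2$ and $S_r(E)$ has cotype 2 for some $r\le2$.
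\end{rem}

\section{An application of $K$-convexity}\label{sec-Kconvex}

With Theorem \ref{thm-core} at hand we can adapt the Banach space arguments of \cite{P80,P78}. Let $\Omega=\{-1,1\}^n$, and let $P_k$ be the projection onto the Walsh functions of degree $k$. For $0<\delta<1$, the operator
\[
U_\delta=\sum_{k\text{ odd}}\delta^kP_k
\]
is half the difference of the convolutions by the probability densities $\prod_i(1\pm\delta\eps_i)$. It is therefore a contraction on $L_2(\Omega;Y)$ for every Banach space $Y$.

We use Pisier's theorem \cite{P82}: if $Y$ has type $p>1$, there is $B\ge1$ such that $\norm{P_k}\le B^k$ on $L_2(\Omega;Y)$ for all $k$ and $n$. In this case
\begin{equation}\label{Kconv}
\norm{P_1}\le B,\qquad\norm{U_\delta-\delta P_1}\le2B^3\delta^3\quad\Big(0<\delta\le\frac1{2B}\Big).
\end{equation}
These bounds pass to subspaces and quotients of $Y$.

\begin{lem}\label{lem-Kconv}
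If $X$ is a subquotient of $R\oplus C$, then \eqref{Kconv} holds for $Y=S_2(X)$ with an absolute constant $B$. If $X$ is a subquotient of a noncommutative $L_r$ space, $1<r<\infty$, it holds with some constant $B$.
\end{lem}

\begin{proof}
A complex interpolation space between a Hilbert space and any Banach space has nontrivial type. The Haagerup tensor product commutes with interpolation, so
\[
S_2(C)=[C\otimes_hC\otimes_hC,\ R\otimes_hC\otimes_hR]_{\frac12},
\]
and the first endpoint is a Hilbert space. The case of $R$ is symmetric. Likewise, $S_2(L_r)$ interpolates between the Hilbert space $S_2(L_2)$ and either $S_2(L_1)$ or $S_2(L_\infty)$. Finally, \eqref{Kconv} is a local property, and $S_2(\cdot)$ respects subspaces and quotients.
\end{proof}

For $u:E\to F$, let $\kappa(u)$ be the supremum over $n$ and $N$ of the norms of
\[
P_1\otimes I\otimes u:L_2(\Omega;S_2^N(E))\to L_2(\Omega;S_2^N(F)).
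\]
By duality, $\kappa(u^*)=\kappa(u)$.

\begin{lem}\label{lem-type}
We have $t_2(u)\le c_2(E^*)\,\kappa(u)$.
\end{lem}

\begin{proof}
Let $x_k\in M_N(E)$ with $\sum\norm{x_k}^2\le1$. Let $y\in L_2(\Omega;L_2(\varphi;F^*))$ have norm 1, and put $y_k=\E(\eps_ky)$. Then
\[
\Big|\E\Big[\sum_k\eps_ku(x_k),y\Big]_\varphi\Big|=\Big|\sum_k[x_k,u^*(y_k)]_\varphi\Big|
\le\Big(\sum_k\norm{u^*(y_k)}_{L_1(\varphi;E^*)}^2\Big)^{\frac12}.
\]
By \eqref{cotype}, the right side is at most $c_2(E^*)\norm{u^*(P_1y)}\le c_2(E^*)\kappa(u^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-G}]
Put $\lambda=c_2(E^*)c_2(F)$, which is at least 1 for nonzero spaces. Theorem \ref{thm-core} and Lemma \ref{lem-type} give
\begin{equation}\label{gk}
\gamma(u)\le6\lambda\,\kappa(u).
\end{equation}

Suppose first that $\gamma(u)<\infty$. Write $P_1=\delta^{-1}U_\delta-\delta^{-1}(U_\delta-\delta P_1)$. We estimate the second term on the subquotient through which $u$ factors. By Lemma \ref{lem-Kconv},
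\[
\kappa(u)\le\delta^{-1}\norm{u}_{cb}+2B^3\delta^2\gamma(u).
\]
Choose $\delta=(24B^3\lambda)^{-1/2}$. Then \eqref{gk} becomes $\gamma(u)\le6\lambda\delta^{-1}\norm{u}_{cb}+\frac12\gamma(u)$. This gives $\gamma(u)\le c\lambda^{3/2}\norm{u}_{cb}$.

Now let $u$ be the pointwise limit of finite rank maps $u_\alpha$ with bounded cb-norms. Each $\gamma(u_\alpha)$ is finite, so the first case and Lemma \ref{lem-Kconv} give
\[
\kappa(u)\le\sup_\alpha\kappa(u_\alpha)\le B\sup_\alpha\gamma(u_\alpha)<\infty .
\]
By \eqref{gk}, $\gamma(u)$ is finite, and the first case applies to $u$.
\end{proof}

\begin{prop}\label{prop-quot}
Let $F$ have matrix cotype 2, and let $X\subseteq F$ be a closed subspace such that $S_2(X)$ satisfies \eqref{Kconv}. Then $c_2(F/X)\le5B^{3/2}c_2(F)$.
\end{prop}

\begin{proof}
Suppose that $\sum\eps_kz_k$ has norm less than 1 in $L_2(\Omega;L_2(\varphi;F/X))$. Lift it to an element $y$ of norm less than 1 in $L_2(\Omega;L_2(\varphi;F))$. The function $w=y-P_1y$ has its coefficients in $X$, and $P_1w=0$. Since $\delta P_1y=U_\delta y-U_\delta w$, \eqref{Kconv} gives
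\[
\norm{P_1y}\le\delta^{-1}+2B^3\delta^2\big(1+\norm{P_1y}\big).
\]
With $\delta=(4B^3)^{-1/2}$ we get $\norm{P_1y}\le5B^{3/2}$. The Rademacher coefficients of $y$ are liftings of the $z_k$. It remains to apply \eqref{cotype} in $F$ to these coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-small}]
Preduals have matrix cotype 2 by Proposition \ref{prop-ex}(2). So do $\M_*/X$ and $\N_*/Y$, by Lemma \ref{lem-Kconv} and Proposition \ref{prop-quot}. So does $(X^\perp)^*=(\M_*/X)^{**}$, by Proposition \ref{prop-ex}(3). Now apply Theorem \ref{thm-G}.
\end{proof}

\begin{rem}
A recent preprint of Gao, Huang, Xu and Zhu \cite{GHXZ} shows that the Banach space $L_1(\M)/H_1$ has cotype 2 for every finite subdiagonal algebra. The $\ell_1$-sum over $N$ of the spaces $S_1^N(L_1(\M)/H_1)$ is again a quotient of this kind. Their result thus implies that $L_1(\M)/H_1$ has matrix cotype 2, so our three theorems apply to noncommutative Hardy quotients. Nothing else in this paper depends on \cite{GHXZ}.
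\end{rem}

\section{The change of density}\label{sec-density}

Let $u:A\to F$ be as in Theorem \ref{thm-M}. We assume $\norm{u}_{cb}=1$ and put $c=c_q(F)\ge1$. The first step adapts Pisier's extremal argument \cite{P86}. The new point is that one state on $A$ serves all matrix levels.

\begin{lem}\label{lem-state}
There is a state $f$ on $A$ such that
\[
\norm{u(y)}_{L_1(\psi;F)}\le5c\,\big((\psi\otimes f)(y)\big)^{\frac1q}
\]
for all $(M_{N'},\psi)$ and all $y\in M_{N'}(A)$ with $0\le y\le1$.
\end{lem}

\begin{proof}
By \eqref{cotype}, for $x_k\in M_N(A)$ we have
\begin{equation}\label{q1}
\Big(\sum_k\norm{u(x_k)}_{L_1(\varphi;F)}^q\Big)^{\frac1q}\le c\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kx_k\Big\| .
\end{equation}
Let $\pi\le c$ be the supremum of the left side over all $(M_N,\varphi)$ and all $x_k\ge0$ with $\sum x_k\le1$. Given $\eta>0$, choose such a family and a norm one functional $\xi$ on $\ell_q(L_1(\varphi;F))$ with $\xi((u(x_k))_k)\ge\pi-\eta$.

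For $a,b$ in the unitization $\tilde A$, put $\beta(a,b)=\xi((u(ax_kb))_k)$. By \eqref{q1},
\[
\Big|\sum_i\beta(a_i,b_i)\Big|\le c\,\Big\|\sum_ia_ia_i^*\Big\|^{\frac12}\Big\|\sum_ib_i^*b_i\Big\|^{\frac12}.
\]
So there are states $f_1,f_2$ on $\tilde A$ with $|\beta(a,b)|\le cf_1(aa^*)^{1/2}f_2(b^*b)^{1/2}$. By the Jordan decomposition, there is also a state $f_3$ such that
\[
\operatorname{Re}\big(\beta(a,1)+\beta(1,a)\big)\le2cf_3(a)\qquad(a\ge0).
\]
Put $f_\eta=\frac13(f_1+f_2+f_3)$.

Given $y$ and $\psi$, let $s=(\psi\otimes f_\eta)(y)$ and $d=1-(1-y)^{1/2}$. Then $0\le d^2\le d\le y$. In $M_{N'}\otimes M_N\otimes A$ consider the positive elements $x_k'=(1-d)x_k(1-d)$. We have $\sum x_k'+y\le1$. Hence, for the state $\psi\otimes\varphi$,
\begin{equation}\label{perturb}
\sum_k\norm{u(x_k')}_{L_1}^q+\norm{u(y)}_{L_1}^q\le\pi^q .
\end{equation}
Take the density of $\psi$ diagonal, with entries $\sigma_i$, and put $m=(\psi\otimes I)(d)$. The slice of $x_k'$ by $\psi$ is
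\[
x_k-mx_k-x_km+\sum_{i,j}\sigma_i\,d_{ij}x_kd_{ji}.
\]
Slice maps are contractive. Applying $\xi$ and the Cauchy--Schwarz inequality, we get
\begin{align*}
\Big(\sum_k\norm{u(x_k')}_{L_1}^q\Big)^{\frac1q}
&\ge\pi-\eta-2cf_3(m)-c\,(\psi\otimes f_1)(d^2)^{\frac12}(\psi\otimes f_2)(d^2)^{\frac12}\\
&\ge\pi-\eta-9cs .
\end{align*}
Together with \eqref{perturb}, this gives $\norm{u(y)}_{L_1}^q\le q\pi^{q-1}(\eta+9cs)$. Note that $(9q)^{1/q}\le5$. Take a weak$^*$ cluster point of $f_\eta$ as $\eta\to0$, and let $f$ be a state on $A$ that dominates its restriction.
\end{proof}

For $j\in\mathbb Z$ let $h_j(t)=\min(1,(2^jt-1)_+)$. For $t\ge0$, the number $2^{-j}h_j(t)$ is the length of $[2^{-j},2^{1-j}]\cap[0,t]$. Also $h_j(t)\le|2^jt|^r$ for every $r>0$. When $q=2$ we need a second step, in which independent copies remove the dependence on $\norm{x}$.

\begin{lem}\label{lem-endpoint}
Let $q=2$. There are a state $g$ on $A$ and an absolute constant $K_0$ such that
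\[
\norm{u(x)}_{L_1(\psi;F)}\le K_0\,c^{\frac32}\big((\psi\otimes g)(x^2)\big)^{\frac12}
\]
for all $(M_N,\psi)$ and all self-adjoint $x\in M_N(A)$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{apriori}
\norm{u(x)}_{L_1(\psi;F)}\le K_0\,c^{\frac32}\norm{(\psi\otimes I)(x^2)}_A^{\frac12}.
\end{equation}
Assume $\norm{(\psi\otimes I)(x^2)}\le1$. Put
\[
W=\frac1{\sqrt n}\sum_{i=1}^n\eps_i\pi_i(x)\in M_N^{\otimes n}\otimes A,\qquad\mu=(\psi^{\otimes n}\otimes f)(W^6),
\]
with $f$ as in Lemma \ref{lem-state}. We have
\[
W=W_0+\sum_{j\ge0}2^j\big(h_{-j}(W)-h_{-j}(-W)\big),\qquad\norm{W_0}\le1 .
\]
By Lemma \ref{lem-state} and interpolation between $L_1$ and $L_\infty$,
\[
\norm{u(h_{-j}(\pm W))}_{L_2(\psi^{\otimes n};F)}\le(5c)^{\frac12}(2^{-6j}\mu)^{\frac14}.
\]
Summing over $j$ gives $\norm{u(W)}_{L_2}\le1+16c^{1/2}\mu^{1/4}$. So \eqref{cotype} yields
\[
\norm{u(x)}_{L_1(\psi;F)}\le c\,\big(\E\norm{u(W)}_{L_2}^2\big)^{\frac12}\le c\,\big(1+16c^{\frac12}(\E\mu)^{\frac14}\big).
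\]

It remains to bound $\E\mu$, which we do as in \cite{Bu}. Up to $O(1/n)$, only the 15 pair partitions of six points contribute. Write $x=\sum_l\zeta_l\otimes a_l=\sum_l\zeta_l^*\otimes a_l^*$ with $\psi(\zeta_l^*\zeta_m)=\delta_{lm}$. Then $\sum a_l^*a_l=(\psi\otimes I)(x^2)\le1$. The slice by $\psi^{\otimes n}$ of a term given by a pair partition is a sum over three indices. Each index occurs first in a factor $a_l^*$ and later in a factor $a_l$. This sum is a product of three amplifications of the row $(a_l^*)_l$ and three amplifications of the column $(a_l)_l$, so it has norm at most 1. Thus $\limsup_n\E\mu\le15$, and \eqref{apriori} follows.

Now take finitely many pairs $(\psi_k,x_k)$ and numbers $t_k>0$ with $\sum t_k=1$. Apply \eqref{apriori} to $\bigoplus t_k^{-1/2}x_k$ and the state $\bigoplus t_k\psi_k$. The $S_1(F)$ norm is additive on block diagonal matrices, so the left side is $\sum t_k^{1/2}\norm{u(x_k)}_{L_1(\psi_k;F)}$. Optimizing over $(t_k)$ gives
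\[
\sum_k\norm{u(x_k)}_{L_1(\psi_k;F)}^2\le K_0^2c^3\Big\|\sum_k(\psi_k\otimes I)(x_k^2)\Big\| .
\]
The usual Hahn--Banach separation argument produces the state $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-M}]
Let $x\in M_N(A)$ be a self-adjoint contraction. If $q>2$, write $x=\sum_{j\ge1}2^{-j}(h_j(x)-h_j(-x))$. Lemma \ref{lem-state} gives
\[
\norm{u(x)}_{L_1(\psi;F)}\le10c\sum_{j\ge1}2^{-j(1-\frac2q)}\big((\psi\otimes f)(x^2)\big)^{\frac1q},
\]
and the series converges. If $q=2$, Lemma \ref{lem-endpoint} gives an estimate of the same form, with $g$ in place of $f$. In both cases we use $(\psi\otimes f)(x^2)\le\norm{f_N(x^2)}$, take the supremum over $\psi$, and apply \eqref{sup}. The stated inequality follows by homogeneity and by splitting a general $x$ into real and imaginary parts, since
\[
(\operatorname{Re}x)^2+(\operatorname{Im}x)^2=\tfrac12(x^*x+xx^*).
\]

Finally, $\norm{f_N(xx^*)}^{1/2}$ and $\norm{f_N(x^*x)}^{1/2}$ are the matrix norms of the row and column Hilbert spaces $H_r$ and $K_c$ associated with $f$. The natural map $A\to H_r\oplus K_c$ is a complete contraction. For $q=2$, the inequality says that $u$ induces a cb-map on the closure of its range.
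\end{proof}

\end{document}
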